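\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\Isch}{I_{\mathrm{Sch}}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ep}{\operatorname{Ep}}
\newcommand{\inn}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

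\title{Schwarzian field theory as a scaling limit of SLE loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Jordan curve in the hyperbolic disk determines a circle diffeomorphism, by uniformization of the annulus between the curve and the ideal boundary. We take the SLE$_\kappa$ loop around the origin and condition this annulus to have modulus $\tau$. When $\kappa\to0$ and $\pi^2\kappa/\tau\to\sigma^2$, we prove that the diffeomorphism, modulo M\"obius maps, converges in law to the Schwarzian field theory with coupling $\sigma^2$. The loop merges with the Epstein curve of the diffeomorphism, and the hyperbolic distances between its points give the bi-local observables in the limit. Weighting by the conformal radius produces the measures on a one-parameter family of other Virasoro coadjoint orbits.

For every $\kappa<4$, we also identify the conditioned loop with the planar SLE loop weighted by the Loewner energy of an equipotential. The Schwarzian action then appears exactly, in the logarithmic derivative of the weight with respect to $\tau$.
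\end{abstract}

\tableofcontents

\section{Introduction}

Let $\D$ be the unit disk with its hyperbolic distance $d$, and let $\Sone$ be its ideal boundary. Put $\D^*=\hat{\mathbb C}\setminus\overline\D$ and $G=\operatorname{PSU}(1,1)$. A Jordan curve $\gamma\subset\D$ determines a number $\tau>0$, its \emph{modulus}, and a conformal map $F$ from
\[
\A_\tau=\{e^{-\tau}<|z|<1\}
\]
onto the annulus between $\gamma$ and $\Sone$, with $F(\Sone)=\Sone$. The boundary values of $F$ give an analytic circle diffeomorphism and a parametrization of the curve:
\[
\varphi:=F|_{\Sone},\qquad \gamma(u):=F(e^{-\tau}u),\quad u\in\Sone .
\]
Throughout the paper, a uniformizing map that is defined up to a rotation of its domain is precomposed with an independent uniform rotation.

The \emph{Schwarzian action} is $\Isch(\varphi)=\int_0^{2\pi}e^{2i\theta}\mathcal S[\varphi](e^{i\theta})\,\dd\theta$, where $\mathcal S$ is the Schwarzian derivative. Schwarzian field theory with coupling $\sigma^2$ is the finite measure $\cM_\sigma$ on $G\backslash\Diff^1(\Sone)$ with formal density $\exp(-2\pi\Isch/\sigma^2)$. It is the proposed holographic dual of Jackiw--Teitelboim (JT) gravity on the disk. It was constructed by Bauerschmidt, Losev and Wildemann \cite{BLW}, following \cite{BS,SW}.

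Vargas Pallete, Wang and Wolfram \cite{VWW} expressed $\Isch$ through the Epstein curve of $\varphi$, and as a derivative of the Loewner energy. Since the Loewner energy is the action of the SLE loop \cite{CW}, they anticipated a link between SLE and Schwarzian field theory. They left open both this link and the extension of their geometric picture to random diffeomorphisms. We establish the link, by proving the following for the SLE loop of given modulus:
\begin{enumerate}
\item its diffeomorphism $\varphi$ converges to Schwarzian field theory, at any prescribed coupling;
\item in this limit the loop follows the Epstein curve of $\varphi$, and its renormalized distances give the bi-local observables;
\item before taking any limit, its law is that of the planar SLE loop weighted by the Loewner energy of an equipotential.
\end{enumerate}

\subsection{Relation to Schwarzian field theory}

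For $\kappa\in(0,4)$ set
\[
Q=\frac2{\sqrt\kappa}+\frac{\sqrt\kappa}2,\qquad c=25-6Q^2,\qquad
\alpha_\kappa=\pi\Big(1-\frac\kappa4\Big),\qquad
\lambda=\frac{Q^2}2-2=\frac{2\alpha_\kappa^2}{\pi^2\kappa}.
\]
Let $\bP_{\kappa,\tau}$ be the SLE$_\kappa$ loop measure in $\D$ \cite{Zhan}, restricted to loops that surround $0$ and conditioned on having modulus $\tau$. We use the version of this probability measure that is continuous in $\tau$. It is given explicitly in Theorem~\ref{thm:energy}. Our scaling regime is
\begin{equation}\label{eq:regime}
\kappa\to0,\qquad \frac{\pi^2\kappa}{\tau}\to\sigma^2\in(0,\infty).
\end{equation}

\begin{thm}[See Section~\ref{sec:mobius}]\label{thm:main}
In the regime \eqref{eq:regime}, the law under $\bP_{\kappa,\tau}$ of the class $[\varphi]\in G\backslash\Diff^1(\Sone)$ converges weakly to the normalized Schwarzian measure $\cM_\sigma/|\cM_\sigma|$.
\end{thm}

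Although $\kappa\to0$, the limit is not semiclassical. The loop has hyperbolic area of order $1/\kappa$, and its small fluctuations accumulate along its length to give the full measure $\cM_\sigma$.

The Schwarzian measure belongs to a family $(\cL^\alpha_\sigma)_{\alpha^2\le\pi^2}$ of measures attached to Virasoro coadjoint orbits, recalled in Section~\ref{sec:schw}. Here $\alpha$ is real or imaginary. Let $r(\gamma)$ be the conformal radius at $0$ of the interior of $\gamma$, and define probability measures
\[
\dd\bP^\alpha_{\kappa,\tau}\ \propto\ r(\gamma)^{\lambda-2\alpha^2/(\pi^2\kappa)}\,\dd\bP_{\kappa,\tau},\qquad\alpha^2<\pi^2 .
\]
Thus $\bP_{\kappa,\tau}$ is the case $\alpha=\alpha_\kappa$.

\begin{thm}[See Proposition~\ref{prop:radius} and Section~\ref{sec:loop}]\label{thm:orbits}
Let $\alpha^2<\pi^2$. For all $\kappa\in(0,4)$ and $\tau>0$,
\begin{equation}\label{eq:partition}
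\E^0_{\kappa,\tau}\Big[r(\gamma)^{-2\alpha^2/(\pi^2\kappa)}\Big]=\frac{\alpha}{\sin\alpha}\exp\Big(\frac{2\alpha^2\tau}{\pi^2\kappa}\Big).
\end{equation}
In the regime \eqref{eq:regime}, the law of $\varphi\in\Diff^1(\Sone)$ under $\bP^\alpha_{\kappa,\tau}$ converges weakly to $\cL^\alpha_\sigma/|\cL^\alpha_\sigma|$.
\end{thm}

The right-hand side of \eqref{eq:partition} is the total mass of $\cL^\alpha_\sigma$ for $\sigma^2=\pi^2\kappa/\tau$. The partition functions of the two models therefore agree before passing to the limit.

\subsection{Relation to Epstein curves}

The Epstein curve of a metric $e^{s(\theta)}\dd\theta$ on $\Sone$ is the envelope of the horocycles determined by the metric. By \cite[(3.1)]{VWW}, it is parametrized by
\begin{equation}\label{eq:epstein}
e^{i\theta}\longmapsto e^{i\theta}\Big(1-\frac{2}{e^{s(\theta)}+1+is'(\theta)}\Big).
\end{equation}
Let $\Ep_\tau$ be the Epstein curve of $(2/\tau)\,\varphi_*\dd\theta$, and let $A(\gamma)$ be the hyperbolic area enclosed by $\gamma$. The \emph{bi-local observable} is
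\[
\cO(\varphi;u,v)=\frac{|\varphi'(u)\varphi'(v)|^{1/2}}{|\varphi(u)-\varphi(v)|}.
\]

\begin{thm}[See Sections~\ref{sec:loop} and~\ref{sec:mobius}]\label{thm:holo}
In the regime \eqref{eq:regime}, the quantities
\[
\sup_{u\in\Sone}d\big(\gamma(u),\Ep_\tau(\varphi(u))\big),\qquad
\sup_{u,v\in\Sone}\Big|\tau e^{d(\gamma(u),\gamma(v))/2}-\frac1{\cO(\varphi;u,v)}\Big|,\qquad
\tau A(\gamma)-2\pi
\]
tend to $0$ in probability under $\bP_{\kappa,\tau}$. Consequently, the function $(u,v)\mapsto\tau e^{d(\gamma(u),\gamma(v))/2}$ converges in law, for the uniform topology, to $1/\cO$ under $\cM_\sigma/|\cM_\sigma|$.
\end{thm}

In particular, $d(\gamma(u),\gamma(v))-2\log(2/\tau)$ converges in law to the renormalized length $-\log(4\cO^2)$ of \cite[Prop.~1.5]{VWW}. This holds jointly for any finite collection of geodesics, crossing or not. A sample of $\cM_\sigma$ is too rough for \eqref{eq:epstein} to make sense, and the SLE loop provides a regularization.

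\subsection{Relation to Loewner energy}

Let $\eta$ be a Jordan curve separating $0$ from $\infty$. Let $f$ and $g$ be conformal maps from $\D$ and $\D^*$ onto its two sides, fixing $0$ and $\infty$ respectively. The \emph{electrical thickness} and the \emph{Loewner energy} \cite{TT,Wang} of $\eta$ are
\[
\vartheta(\eta)=\log\Big|\frac{g'(\infty)}{f'(0)}\Big|\ge0,\qquad
I^L(\eta)=\frac1\pi\int_\D\Big|\frac{f''}{f'}\Big|^2+\frac1\pi\int_{\D^*}\Big|\frac{g''}{g'}\Big|^2-4\vartheta(\eta).
\]
Consider the equipotential $\eta^\tau=g(e^\tau\Sone)$, and let $f_\tau$ map $\D$ conformally onto its interior, fixing $0$. The loop $f_\tau^{-1}(\eta)\subset\D$ has modulus $\tau$. Its diffeomorphism $\varphi=f_\tau^{-1}\circ g(e^\tau\cdot)$ is the welding of $\eta^\tau$, read from the outside to the inside.

Let $\bS$ be the \emph{shape measure}: the probability law, modulo dilations, of the planar SLE$_\kappa$ loop separating $0$ from $\infty$.

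\begin{thm}[See Section~\ref{sec:energy}]\label{thm:energy}
For all $\kappa\in(0,4)$ and $\tau>0$, the function
\[
p_\tau(\eta)=\prod_{n\ge1}(1-e^{-2n\tau})\ \exp\Big(\frac{26-c}{24}\,I^L(\eta^\tau)+2\vartheta(\eta^\tau)\Big)
\]
is a probability density with respect to $\bS$. If $\eta$ has law $p_\tau\bS$, then $f_\tau^{-1}(\eta)$ has law $\bP_{\kappa,\tau}$.
\end{thm}

The mean of the exponential factor is thus the graded dimension of a Virasoro Verma module. Combining this theorem with the variational formula of \cite{VWW} gives the following.

\begin{cor}\label{cor:score}
With $\cE(\varphi)=\frac1{2\pi}\int_0^{2\pi}|\varphi'(e^{i\theta})|^2\dd\theta$, we have
\[
\partial_\tau\log p_\tau=\sum_{n\ge1}\frac{2n}{e^{2n\tau}-1}-\frac{26-c}{12\pi}\,\Isch(\varphi)-2\big(\cE(\varphi)-1\big).
\]
\end{cor}

\begin{remark}
This gives a heuristic explanation of \eqref{eq:regime}, which is not used in the proofs. For small $\kappa$, the formal weight of $p_\tau\bS$ is $\exp(-(I^L(\eta)-I^L(\eta^\tau))/\kappa)$. Replacing the difference by a derivative gives $\exp(-2\tau\Isch/(\pi\kappa))=\exp(-2\pi\Isch/\sigma^2)$.
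\end{remark}

\subsection{Comments and further directions}

The proofs rest on Proposition~\ref{prop:annulus}. It shows that, under $\bP^0_{\kappa,\tau}$, the function $Q\log|zF'/F|$ is the conditional expectation of a free field on $\A_\tau$. Jensen's inequality then bounds the distortion of $F$ at all scales. On a thin annulus the free field is close to a Brownian bridge, which identifies the limit. Theorem~\ref{thm:main} needs a further argument, because $\alpha_\kappa$ tends to the pole of \eqref{eq:partition} and $\varphi$ escapes to infinity along its $G$-orbit. We show by mass transport that no mass is lost in the quotient.

Two results from Liouville quantum gravity are essential inputs. One is the conformal welding description of the SLE loop, due to Ang, Holden and Sun \cite{AHS23} and building on \cite{She}. The other is a formula of Ang, Remy and Sun \cite{ARS22}, derived from \cite{Wu}. Section~\ref{sec:annulus} adapts the method of \cite{ARS22}, where the field on an annulus is identified from its Markov properties. That paper contains the law of the conformal radius given the modulus for CLE loops and for $\kappa=8/3$; see \cite{ALS} for $\kappa=4$, and \cite{JSW} for a conformal field theory approach to annulus partition functions. We need small $\kappa$, where there is no CLE, and use a symmetric pair of SLE loops instead. The functional $\frac{26-c}{24}I^L+2\vartheta$ already appears in the Cameron--Martin formula for SLE weldings of Baverez and Jego \cite{BJ}. Grunsky determinants and quadratic forms like those in Section~\ref{sec:energy} appear in \cite{Joh}.

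In physics, Mertens, Turiaci and Verlinde \cite{MTV} obtained the Schwarzian theory from Liouville theory at large central charge on a degenerating cylinder. The regime \eqref{eq:regime} is an analogous limit with $c\to-\infty$. Random disks have been proposed as models of JT gravity in \cite{KS,SY,Fer}. Related recent preprints include \cite{Ang,LVWW}; we have not had access to their full texts and use nothing from them.

Our results give a family of random hyperbolic disks of finite area whose boundary theory converges to Schwarzian field theory. They do not cover the model of Stanford and Yang \cite{SY}, a self-avoiding loop of fixed length weighted by its area. Also, we prove convergence of the bi-local observables in law, but not convergence of their moments to the correlation functions computed in \cite{Los}.

\section{Preliminaries}

\subsection{Schwarzian measure}\label{sec:schw}

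Write $\varphi(e^{ix})=e^{i\phi(x)}$ and $\rho=\phi'\circ\phi^{-1}$, so that
\begin{equation}\label{eq:rho}
\cE(\varphi)=\frac1{2\pi}\int_0^{2\pi}\rho\,\dd\theta,\qquad\int_0^{2\pi}\frac{\dd\theta}\rho=2\pi .
\end{equation}
Let $\cL^0_\sigma$ be the following probability measure on $\Diff^1(\Sone)$. The process $\log\phi'(2\pi t)-\log\phi'(0)$, $t\in[0,1]$, is $\sigma$ times a standard Brownian bridge, and $\varphi(1)$ is independent and uniform. Set
\[
\cL^\alpha_\sigma=e^{2\alpha^2\cE/\sigma^2}\cL^0_\sigma .
\]
By \cite[Thms.~1, 3 and 4]{BLW},
\begin{equation}\label{eq:BLW}
|\cL^\alpha_\sigma|=\frac\alpha{\sin\alpha}\,e^{2\alpha^2/\sigma^2}\qquad(\alpha^2<\pi^2),
\end{equation}
and $\cL^\pi_\sigma$ is invariant under post-composition by $G$, with a finite quotient $\cM_\sigma$. Thus
\[
\int U\,\dd\cL^\pi_\sigma=\int\Big(\int_GU(m\circ\varphi)\,\dd m\Big)\cM_\sigma(\dd[\varphi])\qquad\text{for }U\ge0 .
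\]
We normalize the Haar measure $\dd m$ so that $m^{-1}(0)$ is distributed according to hyperbolic area. The next bound is part of the computation of $|\cM_\sigma|$ in \cite{BLW}. We include a proof because the constant matters.

\begin{lem}\label{lem:mass}
We have $|\cM_\sigma|\ge Z_\sigma:=2\pi\sigma^{-2}e^{2\pi^2/\sigma^2}$.
\end{lem}

\begin{proof}
Let $z=m^{-1}(0)$, $P_z(\theta)=|m'(e^{i\theta})|$ and $s=(1+|z|^2)/(1-|z|^2)$. Then $\cE(m\circ\varphi)=\frac1{2\pi}\int P_z^2\rho\,\dd\theta$. The function $P_z(\theta)^2/(2\pi s)$ is a probability density in $\theta$, and also in $\arg z$. The hyperbolic area element is $\dd s\,\dd\arg z$. Jensen's inequality and \eqref{eq:rho} give, for $\varepsilon>0$,
\[
\int_Ge^{-\varepsilon\cE(m\circ\varphi)}\dd m\le\int_0^{2\pi}\!\!\int_1^\infty e^{-\varepsilon s\rho(\theta)}\,\dd s\,\dd\theta\le\frac{2\pi}\varepsilon .
\]
With $\varepsilon=2(\pi^2-\alpha^2)/\sigma^2$ we obtain $|\cL^\alpha_\sigma|\le2\pi|\cM_\sigma|/\varepsilon$. Now use \eqref{eq:BLW} and let $\alpha\uparrow\pi$.
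\end{proof}

\subsection{SLE loop measure}

We recall some facts from \cite{Zhan}; see also \cite[Sec.~1.3]{ACSW}. The SLE$_\kappa$ loop measure $\mu$ on $\hat{\mathbb C}$ is $\sigma$-finite and M\"obius invariant. Its restriction $\mu^{\rm sep}$ to loops separating $0$ from $\infty$ is a multiple of the law of $e^t\eta$, where $(t,\eta)\sim\dd t\otimes\bS$. Here $\bS$ is a probability measure on loops with $|f'(0)|=1$. The loop measures in simply connected domains,
\[
\mu_\Omega(\dd\gamma)=\mathbf 1_{\gamma\subset\Omega}\exp\big(\tfrac c2\Lambda^*(\gamma,\partial\Omega)\big)\,\mu(\dd\gamma),
\]
form a conformally invariant family. The quantity $\Lambda^*(K_1,K_2)$ is the renormalized mass of Brownian loops meeting both sets \cite{FL}. It is symmetric and M\"obius invariant. For $\kappa<4$ the loops are conformally removable \cite{RS,JS}. A special case of \cite[Thm.~1.3]{ACSW} is
\begin{equation}\label{eq:thickness}
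\int e^{-\lambda\vartheta}\dd\bS=\frac{\sin\alpha_\kappa}{\alpha_\kappa}.
\end{equation}
Let $\bS^0$ be the probability measure proportional to $e^{-\lambda\vartheta}\bS$.

\begin{lem}\label{lem:finite}
For $0<a<b<\infty$, the loops that surround $0$ and have modulus in $(a,b)$ have finite and positive $\mu_\D$-mass.
\end{lem}

\begin{proof}
Positivity holds because the modulus of $e^t\eta$ is continuous in $t$ and takes every positive value. By monotonicity of the modulus and Gr\"otzsch's theorem, the loops in question satisfy $e^{-b}\le\max|\gamma|\le r_a$ for some $r_a<1$. Hence they have finite $\mu$-mass.

It remains to bound $\Lambda^*(\gamma,\Sone)$. Fix $r'\in(r_a,1)$. The difference $\Lambda^*(r'\Sone,\Sone)-\Lambda^*(\gamma,\Sone)$ is the mass of Brownian loops in the exterior of $\gamma$ that meet both circles. Map this exterior onto $\D^*$, fixing $\infty$. By the distortion theorem, the spherical distance between the images of the circles is bounded below, uniformly in $\gamma$. Brownian loops in $\D^*$ with spherical diameter bounded below have finite mass.
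\end{proof}

The laws $\bP_{\kappa,\tau}$ and $\bP^0_{\kappa,\tau}$ are therefore defined for almost every $\tau$. Here and below, ``almost every'' refers to the law of the modulus. By the lemma, every set of full measure is dense in $(0,\infty)$.

\subsection{Free fields and conformal welding}

A \emph{free field} on $\hat{\mathbb C}$, $\D$, $\D^*$ or $\A_\tau$ is the Gaussian free field with free boundary conditions associated with the squared norm $\frac1{2\pi}\int|\nabla\cdot|^2$. Unless an additive constant is specified, laws and independence of fields are understood modulo constants. We use the change of coordinates adapted to the cylinder,
\[
X\cdot\Phi:=X\circ\Phi+Q\log|z\Phi'/\Phi| .
\]
It satisfies $(X\cdot\Phi)\cdot\Psi=X\cdot(\Phi\circ\Psi)$. The logarithm vanishes for $\Phi(z)=az^{\pm1}$.

On a boundary circle, let $\nu_X=\lim_{\varepsilon\to0}\varepsilon^{\kappa/4}e^{\sqrt\kappa X_\varepsilon/2}\dd\theta$ be the quantum length, with semicircle averages $X_\varepsilon$ taken in the coordinate $\log z$. It has full support and no atoms. The probability measure $\hat\nu_X=\nu_X/|\nu_X|$ is a function of the boundary values of $X$ modulo constants. Suppose that $\Phi$ is independent of $X$ and extends analytically to a map between boundary circles. Then, by \cite{DS},
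\begin{equation}\label{eq:cov}
\Phi_*\nu_{X\cdot\Phi}=\nu_X .
\end{equation}
An orientation-preserving homeomorphism $w$ from $\Sone$ onto a circle is a \emph{uniform welding} of $(X,X')$ if $w_*\hat\nu_X=\hat\nu_{X'}$ and, given the two fields, $w(1)$ has law $\hat\nu_{X'}$. This determines the conditional law of $w$.

Put $\beta=Q-\sqrt\kappa$, so that $\beta^2=2\lambda$, and put $L(z)=|\log|z||$. For $b\in\{0,\beta\}$, let $M_b$ be the law of $X+a-bL$, where $X$ is a free field on $\D$ with mean zero on $\Sone$ and $a\sim e^{-ba}\dd a$. Write $M_b=\int_0^\infty M_b(\ell)\dd\ell$ for its disintegration over the boundary length. Define $M^*_b$ on $\D^*$ in the same way.

\begin{thm}[\cite{AHS23}]\label{thm:AHS}
Let $H=h+a-\beta L$, where $h$ is a free field on $\hat{\mathbb C}$ with mean zero on $\Sone$ and $a\sim e^{-2\beta a}\dd a$. Independently, let $\eta\sim\bS$. Then $(H\cdot f,H\cdot g)$ has law
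\[
C\int_0^\infty\ell\,M_\beta(\ell)\otimes M_\beta^*(\ell)\,\dd\ell
\]
for some $C\in(0,\infty)$, and $g^{-1}\circ f$ is a uniform welding of this pair.
\end{thm}

This is the main theorem of \cite{AHS23} with one marked point on each side of the loop, as used in \cite[Sec.~7]{ACSW}. The marked sphere and disks are written in their uniform embeddings, which are identified in \cite{AHS24,ARS21}. We need a version without insertions. It follows from the reweighting argument of \cite{AHS24,ACSW}; compare also \cite{BJ}.

\begin{lem}\label{lem:sphere}
Let $\eta\sim\bS^0$, and let $h$ be an independent free field on $\hat{\mathbb C}$. Then $h\cdot f$ and $h\cdot g$ are independent free fields, and $g^{-1}\circ f$ is a uniform welding of them. For any choice of the constant in $h$, their boundary lengths agree.
\end{lem}

\begin{proof}
Fix $t>0$. Let $\omega$ be the sum of the images, under $f$ and $g$, of the uniform probability measures on $e^{-t}\Sone$ and $e^t\Sone$. We weight both descriptions in Theorem~\ref{thm:AHS} by $e^{\beta(H,\omega)}$.

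The harmonic functions $\log|zf'/f|$ and $\log|zg'/g|$ vanish at $0$ and $\infty$. Hence $(H,\omega)$ is the sum of a circle average of $H\cdot f$ and one of $H\cdot g$. In particular the welding remains uniform. By the Cameron--Martin theorem, the restrictions of the two fields to $\{L<t\}$ are now distributed as under
\[
Ce^{-\beta^2t}\int_0^\infty\ell\,M_0(\ell)\otimes M_0^*(\ell)\,\dd\ell .
\]
Moreover, $M_0(\ell)$ is $2/(\sqrt\kappa\,\ell)$ times the law of a free field normalized to have length $\ell$.

On the sphere, let $W$ be the closed region between $f(e^{-t}\Sone)$ and $g(e^t\Sone)$. For $z\in W$, the mean value property gives $\int\log|z-z'|\,\omega(\dd z')=\log|z|+t+\log|g'(\infty)|$. It also gives $\int\log|z'|\,\omega(\dd z')=\log|f'(0)g'(\infty)|$. The covariance of $h$ is $-\log|z-z'|+\log^+|z|+\log^+|z'|$. So on $W$,
\[
\operatorname{Cov}\big(h(z),(h,\omega)\big)=L(z)+\tfrac12(L,\omega)-t-\tfrac12\vartheta,
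\qquad\operatorname{Var}(h,\omega)=2(L,\omega)-2t-\vartheta .
\]
The weight therefore makes $a$ Lebesgue distributed and cancels $-\beta L$ on $W$, up to a constant that is absorbed into $a$. It multiplies the law of $\eta$ by
\[
\exp\big(\tfrac{\beta^2}2\operatorname{Var}(h,\omega)-\beta^2(L,\omega)\big)=e^{-\beta^2t}e^{-\lambda\vartheta}.
\]

In both descriptions $\log\ell$ is now Lebesgue distributed, independently of the fields modulo constants and of the welding. Restricting to $\ell\in[1,2]$ proves the lemma for the fields on $\{L<t\}$, and $t$ is arbitrary.
\end{proof}

Let $Y$ be a free field on $\A_\tau$, with inner and outer lengths $\ell_{\rm in}$ and $\ell_{\rm out}$. By \cite[Thm.~1.5]{ARS22}, where the modulus is our $\tau/2\pi$,
\begin{equation}\label{eq:ratio}
\E\big[(\ell_{\rm in}/\ell_{\rm out})^{2ip/\sqrt\kappa}\big]=\frac{\pi\sqrt\kappa\,p/2}{\sinh(\pi\sqrt\kappa\,p/2)}\,e^{-\tau p^2/2},\qquad p\in\mathbb R .
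\end{equation}
For $n\ne0$ and $0\le y\le\tau$, let $Y_n(y)=\frac1{2\pi}\int_0^{2\pi}Y(e^{ix-y})e^{-inx}\dd x$. The processes $(Y_n)_{n\ge1}$ are independent, centered and complex Gaussian. The covariance of $Y_n$ is the Neumann Green function of $n^2-\partial_y^2$ on $[0,\tau]$. In particular,
\begin{equation}\label{eq:modes}
\E|Y_n(0)|^2=\E|Y_n(\tau)|^2=\frac{\coth n\tau}n .
\end{equation}
The corresponding boundary variance for a free field on a disk is $1/n$.

\section{Free field on the annulus}\label{sec:annulus}

\subsection{Coupling with the loop}

For a loop $\gamma\subset\D$ surrounding $0$, let $f_\gamma$ map $\D$ conformally onto its interior, fixing $0$.

\begin{prop}\label{prop:annulus}
The following holds for almost every $\tau$. Let $\gamma\sim\bP^0_{\kappa,\tau}$, and let $X$ be an independent free field on $\D$. Then
\[
X^-:=X\cdot f_\gamma\qquad\text{and}\qquad Y:=X\cdot F
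\]
are independent free fields on $\D$ and $\A_\tau$. The map $F^{-1}\circ f_\gamma$ is a uniform welding of $X^-$ with the inner boundary of $Y$. For any choice of the constant in $X$, we have $\ell_{\rm in}=|\nu_{X^-}|$ and $\ell_{\rm out}=|\nu_X|$.
\end{prop}

\begin{proof}
\emph{Step 1: two loops.} On pairs of loops with $\eta_1$ inside $\eta_2$, consider the measure
\[
\Big|\frac{f_1'(0)}{g_2'(\infty)}\Big|^\lambda\exp\big(\tfrac c2\Lambda^*(\eta_1,\eta_2)\big)\,\mu^{\rm sep}(\dd\eta_1)\,\mu^{\rm sep}(\dd\eta_2),
\]
where $f_j,g_j$ are the uniformizing maps of $\eta_j$. It is invariant under dilations, and we take its quotient by them. The quotient is invariant under $(\eta_1,\eta_2)\mapsto(1/\eta_2,1/\eta_1)$.

Set $\gamma=f_2^{-1}(\eta_1)$. The first factor equals $e^{-\lambda\vartheta(\eta_2)}r(\gamma)^\lambda$. By conformal invariance of $\mu_\Omega$, the law of $(\eta_2,\gamma)$ is a multiple of $\bS^0\otimes r^\lambda\mu_\D$, restricted to loops $\gamma$ surrounding $0$. By Lemma~\ref{lem:finite}, we may condition on the modulus $\tau$ of the annulus between $\eta_1$ and $\eta_2$. For almost every $\tau$ we obtain an inversion-invariant probability measure under which
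\begin{enumerate}
\item[(a)] $\eta_2\sim\bS^0$, and $f_2^{-1}(\eta_1)\sim\bP^0_{\kappa,\tau}$ is independent of $(f_2,g_2)$;
\item[(b)] $\eta_1\sim\bS^0$, and $g_1^{-1}(\eta_2)$ is independent of $(f_1,g_1)$.
\end{enumerate}
Both statements are modulo dilations, and (b) follows from (a) by inversion.

Let $\Phi$ map $\A_\tau$ onto the annulus between the loops, sending $\Sone$ to $\eta_2$. Let $h$ be an independent free field on $\hat{\mathbb C}$. Its law is invariant under dilations and inversion. Put
\[
X=h\cdot f_2,\qquad F=f_2^{-1}\circ\Phi,\qquad f_\gamma=f_2^{-1}\circ f_1 .
\]
By (a) and Lemma~\ref{lem:sphere}, these have the joint law in the statement. In this realization $X^-=h\cdot f_1$ and $Y=h\cdot\Phi$. Hence the law of $Y$ is invariant under $z\mapsto e^{-\tau}/z$.

\emph{Step 2: independence and welding.} We also have $Y=(h\cdot g_1)\cdot\tilde F$, where $\tilde F=g_1^{-1}\circ\Phi$. By (b), $\tilde F$ is independent of $(h,f_1,g_1)$. It maps the inner circle analytically onto $\Sone$. Lemma~\ref{lem:sphere} for $\eta_1$ shows that $X^-$ is independent of $Y$. The same lemma, with \eqref{eq:cov} applied to $\tilde F$ and $F$, gives the statements on the welding and the lengths.

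\emph{Step 3: the law of $Y$.} Let $\psi\in C_c^\infty(\A_\tau)$ be real with integral zero. Let $V(\psi)$ be the variance of a free field on $\A_\tau$ tested against $\psi$. Let $V_F(\psi)$ be the conditional variance of $(X\circ F,\psi)$ given $F$. Define
\[
\Theta(\psi):=e^{V(\psi)/2}\,\E e^{i(Y,\psi)}
=\E\exp\Big(iQ\big(\log|zF'/F|,\psi\big)+\tfrac12\big(V(\psi)-V_F(\psi)\big)\Big).
\]
We must show that $\Theta\equiv1$.

Solve $-\Delta u=2\pi\psi$ with Neumann boundary conditions. Let $k$ be the product of $u$ with a smooth cutoff that equals $1$ near $\Sone$ and $0$ near the inner circle. Put $\psi_1=-\Delta k/2\pi$ and $\psi_2=\psi-\psi_1$. Both are compactly supported and have integral zero.

Since $zF'/F>0$ on $\Sone$, the harmonic function $\log|zF'/F|$ has zero normal derivative there. Green's formula gives $(\log|zF'/F|,\psi_1)=0$. Next, $k$ is the Neumann potential of $\psi_1$ in $\A_\tau$. The function $k\circ F^{-1}$, extended by zero, is the Neumann potential in $\D$ of the pushforward of $\psi_1$. So for both $V$ and $V_F$, the covariance of $\psi_1$ with any test function $\psi'$ is $(k,\psi')$. It follows that
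\[
\Theta(\psi'+\psi_1)=\Theta(\psi')\qquad\text{for all }\psi',
\]
and in particular $\Theta(\psi)=\Theta(\psi_2)$.

The potential $u-k$ of $\psi_2$ vanishes near $\Sone$ and satisfies the Neumann condition on the inner circle. By the symmetry found in Step~1, the same argument applies to it and gives $\Theta(\psi_2)=\Theta(0)=1$.
\end{proof}

\subsection{Conformal radius}

\begin{prop}\label{prop:radius}
For almost every $\tau$ and all $s>-2/\kappa$,
\begin{equation}\label{eq:laplace}
\E^0_{\kappa,\tau}[r(\gamma)^s]=e^{-s\tau}\,\frac{\pi\sqrt{\kappa s/2}}{\sinh(\pi\sqrt{\kappa s/2})}.
\end{equation}
\end{prop}

\begin{proof}
We use the coupling of Proposition~\ref{prop:annulus}. For a field on $\D$, write $X[t]$ for its average on $e^{-t}\Sone$, and put $U(X)=X[0]-\frac2{\sqrt\kappa}\log|\nu_X|$. Let $\omega$ be the image under $f_\gamma$ of the uniform probability measure on $e^{-1}\Sone$. Since $X^-[1]=(X,\omega)$,
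\[
\big((X,\omega)-X[0]\big)+U(X)=\big(X^-[1]-X^-[0]\big)+U(X^-)+\frac2{\sqrt\kappa}\log\frac{\ell_{\rm in}}{\ell_{\rm out}} .
\]
The three terms on the right are independent, and the first is standard Gaussian.

On the left, decompose $X$ into its harmonic part and an independent field with zero boundary values. Harmonic functions $u$ satisfy $(u,\omega)=u(0)=u[0]$. So the first term involves only the zero boundary field, while $U(X)$ involves only the harmonic part. The Dirichlet Green potential of $\omega$ in $\D$ equals $-\log|z|$ on the support of $\omega$. Given $\gamma$, the first term therefore has variance $-\int\log|z|\,\dd\omega=1-\log r(\gamma)$.

Take characteristic functions. For small $p$ we may cancel $\E e^{ipU(X)}=\E e^{ipU(X^-)}\neq0$. Then \eqref{eq:ratio} gives \eqref{eq:laplace} for $s=p^2/2$. The right-hand side of \eqref{eq:laplace} is holomorphic for $\Re s>-2/\kappa$. The identity extends to this range, because the Laplace transform of a positive measure is singular at its abscissa of convergence.
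\end{proof}

\section{SLE loops and Loewner energy}\label{sec:energy}

We first compute the law $\bP^0_{\kappa,\tau}$, by comparing Proposition~\ref{prop:annulus} with Lemma~\ref{lem:sphere}.

We describe a harmonic function on $\D^*$ modulo constants, or its boundary values, by its coordinates in the basis
\[
(e_j)=\big(n^{-1/2}\Re z^{-n},\ n^{-1/2}\Im z^{-n}\big)_{n\ge1}.
\]
Let $D$ multiply the two coordinates of degree $n$ by $e^{-n\tau}$, and put $T=(I+D^2)^{-1/2}$. The boundary coordinates $x$ of a free field on $\D^*$ are independent $N(0,2)$. By \eqref{eq:modes}, those of $Y(e^{-\tau}\cdot)$ on $\Sone$ are independent $N(0,2\coth n\tau)$. The second law is absolutely continuous with respect to the first, with density
\[
R(x)=\prod_{n\ge1}\tanh(n\tau)\ \exp\big(\tfrac12|TDx|^2\big).
\]

\begin{lem}\label{lem:gauss}
In the setting of Lemma~\ref{lem:sphere}, let $x$ be the boundary coordinates of $h\cdot g$. For every $\tau>0$,
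\[
\E[R(x)\mid f,g]=p^0_\tau(\eta):=\prod_{n\ge1}(1-e^{-2n\tau})\ \exp\Big(\frac{26-c}{24}I^L(\eta^\tau)+\frac{Q^2}2\vartheta(\eta^\tau)\Big).
\]
\end{lem}

\begin{proof}
Let $b$ be the coordinates of $\log|zg'/g|$. Define a symmetric matrix $K$ by
\[
-\log\Big|\frac{g(z)-g(z')}{g'(\infty)(z-z')}\Big|=\sum_{j,l}K_{jl}\,e_j(z)e_l(z').
\]
This is the real form of the Grunsky matrix $B$ of $g$, so $\|K\|\le1$. Harmonic conjugation $J$ is orthogonal and satisfies $JKJ^{-1}=-K$.

The covariance of the harmonic part of $h\circ g$ is $-\log|g(z)-g(z')|$ minus the Dirichlet Green function of $\D^*$. Modulo functions of one variable, this is $\sum(I+K)_{jl}e_j(z)e_l(z')$. Hence, given $(f,g)$, the vector $x$ is Gaussian with mean $Qb$ and covariance $I+K$.

The exterior map of $\eta^\tau$ is $g_\tau=g(e^\tau\cdot)$, and its data are $b_\tau=Db$ and $K_\tau=DKD$. The vector $TDx$ has mean $QTb_\tau$ and a trace class covariance $\Sigma$ with $I-\Sigma=T(I-K_\tau)T$. Since $\|K_\tau\|<1$, Gaussian integration gives
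\[
\E[R(x)\mid f,g]=\prod_{n\ge1}(1-e^{-2n\tau})\ \det(I-K_\tau)^{-1/2}\exp\Big(\frac{Q^2}2\big\langle b_\tau,(I-K_\tau)^{-1}b_\tau\big\rangle\Big).
\]

The eigenvalues of $K_\tau$ are plus and minus the singular values of $B_\tau$. By the determinant formula of Takhtajan and Teo \cite[Ch.~2]{TT},
\[
\det(I-K_\tau)=\det(I-B_\tau B_\tau^*)=e^{-I^L(\eta^\tau)/12}.
\]

The quadratic form equals $\langle Jb_\tau,(I+K_\tau)^{-1}Jb_\tau\rangle$. This is the squared Cameron--Martin norm of $Jb_\tau$ for the restriction of $h$ to $\eta^\tau$. It is therefore the minimum of $\frac1{2\pi}\int_{\hat{\mathbb C}}|\nabla u|^2$ over functions $u$ that equal $\arg(zg_\tau'/g_\tau)\circ g_\tau^{-1}$ on $\eta^\tau$, up to a constant. This boundary function is the angle between the normal to $\eta^\tau$ and the radial direction. So its harmonic extension to the interior is $\arg(zf_\tau'/f_\tau)\circ f_\tau^{-1}$. The formula of Viklund and Wang \cite{VW},
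\[
\int_\D\Big|\nabla\arg\frac{zf_\tau'}{f_\tau}\Big|^2+\int_{\D^*}\Big|\nabla\arg\frac{zg_\tau'}{g_\tau}\Big|^2=\pi\big(I^L(\eta^\tau)+2\vartheta(\eta^\tau)\big),
\]
shows that the quadratic form is $\frac12I^L(\eta^\tau)+\vartheta(\eta^\tau)$. Finally, $1+6Q^2=26-c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy} and of \eqref{eq:partition}]
Take $\tau$ as in Proposition~\ref{prop:annulus}. Under $\bP^0_{\kappa,\tau}$, the homeomorphism $w=e^\tau F^{-1}\circ f_\gamma$ is a uniform welding of two independent boundary fields. Their joint law has density $R$ with respect to the one in Lemma~\ref{lem:sphere}. By Lemma~\ref{lem:gauss}, $w$ has the law of $g^{-1}\circ f$ under $p^0_\tau\bS^0$. Moreover, $g^{-1}\circ f$ is exactly the homeomorphism $w$ of the loop $f_\tau^{-1}(\eta)$.

Suppose that two removable loops around $0$ have the same modulus and the same $w$. Their uniformizing maps then glue to a conformal automorphism of $\D$ fixing $0$, so the loops differ by a rotation. Both laws under consideration are rotation invariant. We conclude that, for almost every $\tau$,
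\begin{equation}\label{eq:version}
f_\tau^{-1}(\eta)\sim\bP^0_{\kappa,\tau}\qquad\text{when}\qquad\eta\sim p^0_\tau\bS^0 .
\end{equation}

The density $p^0_\tau$ is pointwise continuous in $\tau$. By Lemma~\ref{lem:gauss} it has mean one for every $\tau$, so it is continuous in $L^1$ by Scheff\'e's lemma. The maps $f_\tau$ depend continuously on $\tau$, together with their derivatives on $\overline\D$. Thus \eqref{eq:version} defines a continuous version of $\bP^0_{\kappa,\tau}$. For this version, \eqref{eq:laplace} extends to every $\tau$: first for $s\ge0$ by bounded convergence, then for $s>-2/\kappa$ as before. Taking $s=-2\alpha^2/(\pi^2\kappa)$ gives \eqref{eq:partition}.

In particular, we may take for every $\tau$
\begin{equation}\label{eq:untilt}
\dd\bP_{\kappa,\tau}=\frac{\sin\alpha_\kappa}{\alpha_\kappa}\,e^{-\lambda\tau}\,r(\gamma)^{-\lambda}\,\dd\bP^0_{\kappa,\tau}.
\end{equation}
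For $\gamma=f_\tau^{-1}(\eta)$ we have $-\log r(\gamma)=\tau+\vartheta(\eta)-\vartheta(\eta^\tau)$. Insert this into \eqref{eq:untilt}, and use \eqref{eq:thickness} and $Q^2/2-\lambda=2$. The resulting density with respect to $\bS$ is $p_\tau$. It is again continuous in $L^1$ by Scheff\'e's lemma, as are the densities corresponding to $\bP^\alpha_{\kappa,\tau}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:score}]
Reflection in $\Sone$ turns the curves $\eta^\tau$ into interior equipotentials. It turns $\varphi$ into their welding in the convention of \cite{VWW}. So \cite[Thm.~1.7]{VWW} reads $\partial_\tau I^L(\eta^\tau)=-\frac2\pi\Isch(\varphi)$. In the coordinate $f_\tau^{-1}$, the curve $\eta^\tau$ moves with normal velocity $\rho$. Hadamard's formula and \eqref{eq:rho} give $\partial_\tau\log|f_\tau'(0)|=\cE(\varphi)$. Hence $\partial_\tau\vartheta(\eta^\tau)=1-\cE(\varphi)$.
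\end{proof}

\section{Scaling limit}

We work along a sequence satisfying \eqref{eq:regime}, so that $Q^2\tau\to4\pi^2/\sigma^2$. Constants $C$ are uniform along the sequence.

By Section~\ref{sec:energy}, the laws of all the random variables in Theorems~\ref{thm:main}--\ref{thm:holo} are weakly continuous in $\tau$ for fixed $\kappa$. We may therefore perturb each $\tau$ slightly, and assume that it avoids any given null set depending on $\kappa$. In particular, Proposition~\ref{prop:annulus} applies. In Sections~\ref{sec:diffeo} and~\ref{sec:loop} we work under $\bP^0_{\kappa,\tau}$, in the coupling of that proposition.

\subsection{Convergence of the diffeomorphism}\label{sec:diffeo}

Write $F(e^{iz})=e^{i\phi(z)}$. By reflection, $\phi$ is holomorphic in the strip $|\Im z|<\tau$ and continuous on its closure. The function
\[
\xi(z):=\log\phi'(z)=\sum_{n\in\mathbb Z}\xi_ne^{inz}
\]
is holomorphic and periodic in the strip, and real on $\mathbb R$. Its real part is $\log|zF'/F|$ evaluated at $e^{iz}$.

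\begin{lem}\label{lem:jensen}
There is a centered Gaussian holomorphic function $\zeta(z)=\sum_{n\ne0}\zeta_ne^{inz}$ in the strip such that $\xi-\xi_0=\E[\zeta\mid F]$. Here $\zeta_{-n}=\overline{\zeta_n}$, and $(\zeta_n)_{n\ge1}$ are independent complex Gaussians with
\begin{equation}\label{eq:zeta}
\E|\zeta_n|^2=\frac2{Q^2n\sinh2n\tau}\le\frac1{Q^2\tau n^2}.
\end{equation}
\end{lem}

\begin{proof}
The field $X$ is centered and independent of $F$. Hence $\E[Y_n(y)\mid F]=Q\,\xi_n\cosh ny$ for $y<\tau$. Let $y\uparrow\tau$, using the continuity of $Y_n$ in $L^2$. Then $\zeta_n=Y_n(\tau)/(Q\cosh n\tau)$ has the required properties by \eqref{eq:modes}.
\end{proof}

\begin{prop}\label{prop:bridge}
The law of $\varphi$ under $\bP^0_{\kappa,\tau}$ converges weakly to $\cL^0_\sigma$ in $\Diff^1(\Sone)$.
\end{prop}

\begin{proof}
By \eqref{eq:zeta}, $\E|\zeta(x)-\zeta(x')|^2\le C|x-x'|$ for real $x,x'$. By Kolmogorov's criterion, the $1/4$-H\"older seminorm of $\zeta$ on $\mathbb R$ has bounded expectation. By Lemma~\ref{lem:jensen} and Jensen's inequality, the same holds for $\xi$. Since $\int_0^{2\pi}e^\xi=2\pi$, the function $\xi$ has a real zero. So $\xi|_{\mathbb R}$ is tight for the uniform norm, and $\E\|\xi\|_{L^\infty(\mathbb R)}\le C$.

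For $n\ge1$, the difference $Y_n(0)-Q\xi_n$ is the $n$-th Fourier coefficient of $X\circ\varphi$. The covariance of $X$ on $\Sone$ is $-2\log|u-v|$. Hence
\[
\E|Y_n(0)-Q\xi_n|^2\le C\,\E\iint_{[0,2\pi]^2}\big|\log|e^{i\phi(x)}-e^{i\phi(x')}|\big|\,\dd x\,\dd x'\le C\big(1+\E\|\xi\|_{L^\infty(\mathbb R)}\big)\le C .
\]
Thus $\xi_n-Y_n(0)/Q\to0$ in $L^2$. The variables $Y_n(0)/Q$ are independent complex Gaussians, with variances
\[
\frac{\coth n\tau}{Q^2n}\longrightarrow\frac{\sigma^2}{4\pi^2n^2}.
\]
These limits describe the nonconstant Fourier coefficients of $\sigma$ times a standard Brownian bridge. This identifies the limit of $\xi-\xi(0)$.

By rotation invariance of the loop, $\varphi(1)$ is uniform and independent of $\xi$. Finally, $\varphi$ is a continuous function of $\varphi(1)$ and $\xi-\xi(0)$.
\end{proof}

\subsection{Convergence of the loop}\label{sec:loop}

We now control $F$ up to the fractal boundary. Below, $o(1)$ denotes a possibly complex error whose supremum over the circle tends to $0$ in probability.

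\begin{lem}\label{lem:distortion}
For $x\in\mathbb R$,
\[
\phi(x+i\tau)=\phi(x)+i\tau\phi'(x)\,(1+o(1)),\qquad\tau\xi'(x)=o(1).
\]
\end{lem}

\begin{proof}
For $0\le j\le\lceil2\pi/\tau\rceil$, let $x_j=j\tau$, and let $B_j$ be the square $|\Re z-x_j|<\tau$, $|\Im z|<\tau$. Define
\[
u_j(z)=\frac{\phi(z)}{\phi'(x_j)}-z,\qquad\delta^4=\sum_j\tau^{-2}\int_{B_j}|u_j'|^4 .
\]
For $z=x+iy\in B_j$, we split the Fourier series at $|n|=1/\tau$. By \eqref{eq:zeta},
\[
v:=\E|\zeta(z)-\zeta(x_j)|^2\le\frac C{Q^2}\Big(\sum_{1\le n\le1/\tau}\tau+\sum_{n>1/\tau}\frac{e^{-2n(\tau-|y|)}}n\Big)\le\frac C{Q^2}\log\frac{e\tau}{\tau-|y|}.
\]
We have $|u_j'(z)|\le e^{|\xi(z)-\xi(x_j)|}-1$, and $w\mapsto(e^{|w|}-1)^4$ is convex on $\mathbb C$. Lemma~\ref{lem:jensen} gives
\[
\E|u_j'(z)|^4\le\E\big(e^{|\zeta(z)-\zeta(x_j)|}-1\big)^4\le Cv^2e^{Cv}.
\]
Therefore, for large $Q$,
\[
\E\delta^4\le\frac C{\tau Q^4}\int_0^1\log^2(e/s)\,(e/s)^{C/Q^2}\dd s\le C\kappa .
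\]

By Morrey's inequality, the oscillation of $u_j$ on $\overline{B_j}$ is at most $C\tau\delta$. By the Cauchy estimates, $|u_j'(x)|+\tau|u_j''(x)|\le C\delta$ for real $x$ with $|x-x_j|\le\tau/2$. For such $x$, and for $\delta$ small, we obtain
\[
\phi(x+i\tau)-\phi(x)=i\tau\phi'(x_j)(1+O(\delta)),\quad\phi'(x)=\phi'(x_j)(1+O(\delta)),\quad\tau\xi'(x)=O(\delta).
\]
These intervals cover $[0,2\pi]$.
\end{proof}

\begin{prop}\label{prop:geometry}
Under $\bP^0_{\kappa,\tau}$, the three quantities in Theorem~\ref{thm:holo} tend to $0$ in probability. Moreover,
\begin{equation}\label{eq:cr}
-\tau^{-1}\log r(\gamma)=\cE(\varphi)+o(1).
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:bridge}, $\log\rho$ is tight in the space of continuous periodic functions. In the coordinates $e^{i\theta-y}$, Lemma~\ref{lem:distortion} then places $\gamma$ between two graphs $y=(1\pm o(1))\tau\rho(\theta)$. It separates them, because it surrounds $0$. The hyperbolic area element is $\dd\theta\,\dd y/\sinh^2y$. By \eqref{eq:rho},
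\[
\tau A(\gamma)=\int_0^{2\pi}\frac{\dd\theta}\rho+o(1)=2\pi+o(1).
\]
Next, $-\log r(\gamma)$ is the integral of $y$ against harmonic measure on $\gamma$ seen from $0$. The interior of $\gamma$ contains a centered disk of radius $1-o(1)$, so this measure tends weakly to the uniform measure on $\Sone$. Tightness of $\rho$ and \eqref{eq:rho} give \eqref{eq:cr}.

For $u=e^{ix}$, formula \eqref{eq:epstein} with $e^s=2/(\tau\rho)$ reads
\[
\Ep_\tau(\varphi(u))=\varphi(u)\Big(1-\frac{2\tau\phi'(x)}{2+\tau\phi'(x)-i\tau\xi'(x)}\Big).
\]
By Lemma~\ref{lem:distortion}, this point and $\gamma(u)$ both have the form $\varphi(u)\big(1-\tau\phi'(x)(1+o(1))\big)$. We now use
\[
\sinh\frac{d(z,z')}2=\frac{|z-z'|}{\sqrt{(1-|z|^2)(1-|z'|^2)}}.
\]
It shows that the distance between the two points is $o(1)$. It also shows that, uniformly in $u$ and $v$,
\[
2\tau\sinh\frac{d(\gamma(u),\gamma(v))}2=\frac{|\varphi(u)-\varphi(v)|}{|\varphi'(u)\varphi'(v)|^{1/2}}+o(1).
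\]
The left-hand side differs from $\tau e^{d(\gamma(u),\gamma(v))/2}$ by at most $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Formula \eqref{eq:partition} was proved in Section~\ref{sec:energy}. Put $W=r(\gamma)^{-2\alpha^2/(\pi^2\kappa)}$, so that $\bP^\alpha_{\kappa,\tau}\propto W\bP^0_{\kappa,\tau}$. By Proposition~\ref{prop:bridge} and \eqref{eq:cr}, the pair $(\varphi,W)$ converges in law to $(\varphi,e^{2\alpha^2\cE(\varphi)/\sigma^2})$ under $\cL^0_\sigma$. Choose $p>1$ with $p\alpha^2<\pi^2$. By \eqref{eq:partition}, $W$ is bounded in $L^p$. It is therefore uniformly integrable, and the weighted laws converge.
\end{proof}

\subsection{Passing to the M\"obius quotient}\label{sec:mobius}

For $\alpha=\alpha_\kappa$ the weight $W$ has mean of order $1/\kappa$, and uniform integrability fails. We use M\"obius invariance instead.

Let $m_\varphi\in G$ be the map that agrees with $\varphi$ at $1$, $i$ and $-1$. Fix a continuous function $\chi_0\ge0$ on $G$, with compact support and integral $1$, and set $\chi(\varphi)=\chi_0(m_\varphi)$. Since $G$ is unimodular, $\int_G\chi(m^{\pm1}\circ\varphi)\,\dd m=1$ for every $\varphi$. We call an event \emph{invariant} if it is unchanged when $F$ is replaced by $m\circ F$, for all $m\in G$.

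\begin{lem}\label{lem:transport}
For almost every $\tau$, every invariant Borel event $E$ satisfies
\[
\bP_{\kappa,\tau}(E)\ge\E_{\kappa,\tau}\big[\mathbf 1_E\,\chi(\varphi)A(\gamma)\big].
\]
\end{lem}

\begin{proof}
We have $A(\gamma)=\int_G\mathbf 1_{0\in\inn m(\gamma)}\,\dd m$. Since $\mu_\D$ is $G$-invariant,
\begin{align*}
\int_E\mathbf 1_{0\in\inn\gamma}\,\chi(\varphi)A(\gamma)\,\dd\mu_\D
&=\int_G\int_E\mathbf 1_{0\in\inn m^{-1}(\gamma)}\,\chi(m^{-1}\circ\varphi)\,\mathbf 1_{0\in\inn\gamma}\,\dd\mu_\D\,\dd m\\
&\le\int_E\mathbf 1_{0\in\inn\gamma}\,\dd\mu_\D .
\end{align*}
The modulus is invariant, so we may disintegrate this inequality over $\tau$. The invariant $\sigma$-field is generated by $m_\varphi^{-1}\circ F$, and is hence countably generated. The exceptional set of $\tau$ can therefore be chosen independently of $E$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:holo}]
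Let $\mathcal U\subset G\backslash\Diff^1(\Sone)$ be open, and let $\varepsilon>0$. Let $E_\varepsilon$ be the event that the three quantities in Theorem~\ref{thm:holo} are less than $\varepsilon$ in absolute value. It is invariant, because $d$, $A$ and $\cO$ are M\"obius invariant and the Epstein curve is M\"obius equivariant \cite[Sec.~2.3]{VWW}.

Lemma~\ref{lem:transport} and \eqref{eq:untilt} give
\[
\bP_{\kappa,\tau}\big([\varphi]\in\mathcal U,\,E_\varepsilon\big)\ge\frac{e^{-\lambda\tau}\sin\alpha_\kappa}{\tau\alpha_\kappa}\ \E^0_{\kappa,\tau}\Big[\mathbf 1_{[\varphi]\in\mathcal U}\,\mathbf 1_{E_\varepsilon}\,\chi(\varphi)\,r(\gamma)^{-\lambda}\,\tau A(\gamma)\Big].
\]
We have $\sin\alpha_\kappa/\alpha_\kappa\sim\kappa/4$ and $\lambda\tau\to2\pi^2/\sigma^2$. So the prefactor tends to
\[
\frac{\sigma^2}{4\pi^2}\,e^{-2\pi^2/\sigma^2}=\frac1{2\pi Z_\sigma}.
\]
By Propositions~\ref{prop:bridge} and~\ref{prop:geometry}, the pair $\big(\varphi,\mathbf 1_{E_\varepsilon}r(\gamma)^{-\lambda}\tau A(\gamma)\big)$ converges in law to $\big(\varphi,2\pi e^{2\pi^2\cE(\varphi)/\sigma^2}\big)$ under $\cL^0_\sigma$. The function $\mathbf 1_{[\varphi]\in\mathcal U}\,\chi(\varphi)$ is nonnegative and lower semicontinuous. Fatou's lemma and Lemma~\ref{lem:mass} now give
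\[
\liminf\bP_{\kappa,\tau}\big([\varphi]\in\mathcal U,\,E_\varepsilon\big)\ge\frac1{Z_\sigma}\int\mathbf 1_{[\varphi]\in\mathcal U}\,\chi\,\dd\cL^\pi_\sigma=\frac{\cM_\sigma(\mathcal U)}{Z_\sigma}\ge\frac{\cM_\sigma(\mathcal U)}{|\cM_\sigma|}.
\]
Theorem~\ref{thm:main} follows from the portmanteau theorem.

Taking $\mathcal U$ to be the whole space gives $\bP_{\kappa,\tau}(E_\varepsilon)\to1$, which is the first assertion of Theorem~\ref{thm:holo}. The second follows because $[\varphi]\mapsto1/\cO(\varphi;\cdot,\cdot)$ is continuous for the uniform norm.
\end{proof}

\end{document}
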